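\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\A{\mathbb{A}}
\newcommand\bH{\mathbb{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\cK{\mathcal{K}}
\newcommand\cE{\mathcal{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\tM{\widetilde{\mathcal{M}}}
\newcommand\be{\mathbf{e}}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The G-closure of two isotropic elastic materials\\ is not semialgebraic}
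\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we study the set of homogenized elasticity tensors obtained by mixing two isotropic materials in a given proportion. In the scalar diffusive case, this set is described by finitely many rational inequalities, and a similar description has long been sought in elasticity. We prove that none exists. In dimension $d\geq3$, for any two materials with different bulk moduli and different shear moduli, and for every volume fraction in $(0,1)$, the set is not semialgebraic, nor even subanalytic. The reason is a new bound, valid for all microstructures. If a composite contains a small fraction $\theta$ of the material which is stiffer in shear and has the largest possible bulk modulus, then its shear modulus lies within $C\theta^2\log(1/\theta)$ of the Hashin--Shtrikman value. We show that this order is attained. The set of volume fractions, bulk moduli and shear moduli of isotropic composites is therefore not semialgebraic either, in any dimension $d\geq2$.
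\end{abstract}

\section{Introduction}

Let $d\geq2$, let $B$ be the unit ball of $\R^d$, and let $A_1$ and $A_2$ be two isotropic elasticity tensors. Given characteristic functions $\rho^\eps$ and a load $f\in L^2(B)^d$, we consider the displacement $u^\eps\in H^1_0(B)^d$ such that
$$
-\dv\big(\A^\eps e(u^\eps)\big)=f\quad\mbox{in $B$},\qquad \A^\eps=(1-\rho^\eps)A_1+\rho^\eps A_2,
$$
where $e(u)$ is the symmetric part of $\nabla u$. Suppose that $\rho^\eps$ converges weakly to a constant $\theta$ and that $\A^\eps$ G-converges to a constant tensor $A^\star$. When the microstructure is known, $A^\star$ can be approximated numerically, for instance with the embedded corrector problems of Ehrlacher, Legoll, Stamm and Xiang~\cite{ELSX}. When it is unknown, or has to be designed, one needs the set $G_\theta$ of all possible values of $A^\star$, called the G-closure.

For scalar diffusion, $G_\theta$ was determined by Murat and Tartar~\cite{Tartar} and by Lurie and Cherkaev~\cite{LC}. It is given by finitely many rational inequalities on the eigenvalues of $A^\star$. The elasticity case is a long-standing open problem (see~\cite{Allaire,MiltonBook,MiltonOpen}), even for isotropic $A^\star$. Hashin and Shtrikman~\cite{HS} bounded the bulk and shear moduli separately, and their bounds are attained for well-ordered materials~\cite{FM}. Anisotropic versions were given in~\cite{Avellaneda,MK}. Bounds coupling the two moduli were derived by Berryman and Milton~\cite{BM} for $d=3$ and by Cherkaev and Gibiansky~\cite{CG} for $d=2$. On the side of constructions, Sigmund~\cite{Sigmund} found composites with maximal bulk modulus and low shear modulus. In the limit case where one material is void or rigid, a finite test characterizing $G_\theta$ has recently been given in a preprint of Bogdan~\cite{Bogdan}.

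We recall that a set is \emph{semialgebraic} if it is a finite union of sets defined by finitely many polynomial equalities and inequalities. By the Tarski--Seidenberg theorem, one may also eliminate, or optimize over, any finite number of auxiliary parameters. The classical bounds above are of this type. So are the bounds obtained from all quadratic translations on a fixed number of fields, and the sets of laminates of a given rank.

We prove that $G_\theta$ is not of this type. For $d\geq3$, this holds for every $\theta\in(0,1)$, as soon as the two materials differ in both of their moduli. The obstruction appears in a concrete question: how small can the shear modulus of an isotropic composite be if its bulk modulus is maximal? When the material which is stiffer in shear has a small volume fraction $\theta$, we show that the largest possible distance to the Hashin--Shtrikman value is of exact order
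$$
\theta^2\log(1/\theta).
$$
No semialgebraic function has this behaviour. To our knowledge, both results are new.

The main difficulty is the upper bound, which must hold for arbitrary microstructures and their limits. It rests on two inequalities for Hessians. The first is an integrated form of the maximum principle used for exactly optimal microstructures in~\cite{Liu}. Its integrand is modelled on the special functions of Burkholder~\cite{Burkholder} (see~\cite{Guerra} for a recent related quasiconvexity result). The second compares a singular integral of a nonnegative Hessian with a pointwise function of this Hessian. It uses the monotonicity of an entropy along the heat flow, a technique applied to singular integrals e.g. in~\cite{PV}, and its logarithm is akin to that in M\"uller's estimate for nonnegative Jacobians~\cite{Muller}. For the lower bound, we iterate a variant of the square cell of~\cite{Sigmund}, in the manner of the staircase laminates of~\cite{Faraco}.

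\medskip

The article is organized in five further sections. Section~\ref{sec:pre} fixes the notation and recalls classical facts on G-closures. Our main results, Theorems~\ref{th:iso} and~\ref{th:main}, are stated in Section~\ref{sec:main}, where we also derive a formula for the homogenized tensor of a mixture. The two inequalities for Hessians are proved in Section~\ref{sec:hess}. Section~\ref{sec:constr} contains the construction giving the lower bound, and the proofs are completed in Section~\ref{sec:proofs}. Appendix~\ref{sec:app} lists the standard results of harmonic analysis and real geometry that we use.

\section{Theoretical preliminaries}\label{sec:pre}

We denote by $\cS$ the space of symmetric $d\times d$ matrices and by $\tM$ the space of symmetric endomorphisms of $\cS$, seen as fourth-order tensors. The Euclidean inner product and norm of tensors of any order are written $\cdot$ and $|\cdot|$. We fix an orthonormal basis $(\tau_i)_{1\leq i\leq m}$ of the trace-free matrices of $\cS$, where $m=(d-1)(d+2)/2$. The canonical basis of $\R^d$ is $(\be_i)$, and $\sigma^i=\be_i\otimes\be_i$.

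As in~\cite{ELSX}, an isotropic tensor with Lam\'e coefficients $\lambda$ and $\mu$ is parametrized by $\mu>0$ and $\kappa=2\mu+d\lambda>0$:
$$
A^{\kappa,\mu}\sigma=2\mu\Big(\sigma-\frac{\Tr\sigma}{d}\,\Id\Big)+\kappa\,\frac{\Tr\sigma}{d}\,\Id .
$$
The usual bulk modulus is $\kappa/d$. We set $A_j=A^{\kappa_j,\mu_j}$ and make the following assumption throughout.

\begin{ass}\label{ass}
We have $\mu_1<\mu_2$ and $\kappa_1\neq\kappa_2$.
\end{ass}

The tensor $D=A_2-A_1$ is thus invertible, but need not be positive. The letters $c$ and $C$ denote positive constants depending only on $d$, $A_1$ and $A_2$. Any further dependence is shown by a subscript.

We write $\langle\cdot\rangle$ for the mean over $\T^d=\R^d/\Z^d$ and $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. For $k\in\Z^d\setminus\{0\}$, we set $\omega=k/|k|$. For $\rho\in L^2(\T^d)$, we denote by $T[\rho]$ the mean-zero field of fourth-order tensors with Fourier coefficients
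$$
\widehat{T[\rho]}(k)=\widehat\rho(k)\,\omega^{\otimes4},\qquad k\neq0 .
$$
Lastly, a \emph{Hessian field} is a field $M=\overline M+\nabla^2\phi$ with $\overline M\in\cS$ and $\phi\in H^2(\T^d)$.

\subsection{Classical results on the G-closure}

The homogenized tensor of a periodic, bounded and uniformly elliptic field $\A$ is given by $A^\star\sigma=\langle\A(\sigma+e(w_\sigma))\rangle$, where $w_\sigma$ is periodic and $\dv\big(\A(\sigma+e(w_\sigma))\big)=0$.

\begin{definition}
For $\theta\in[0,1]$, the set $G_\theta\subset\tM$ is the closure of the set of homogenized tensors of the fields $(1-\rho)A_1+\rho A_2$, where $\rho:\T^d\to\{0,1\}$ is measurable and $\langle\rho\rangle=\theta$. We also set
$$
G^{\rm iso}=\big\{(\theta,\kappa,\mu),\quad \theta\in[0,1],\quad A^{\kappa,\mu}\in G_\theta\big\}\subset\R^3 .
$$
\end{definition}

The next statement is classical (see~\cite[Section~2.1]{Allaire} and~\cite{Raitums}).

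\begin{theorem}\label{th:local}
The compact set $G_\theta$ is the set of constant G-limits of the fields $(1-\rho^\eps)A_1+\rho^\eps A_2$, where the characteristic functions $\rho^\eps$ converge weakly to $\theta$. It is invariant under orthogonal changes of frame. If $(\rho,\A)$ is periodic and takes finitely many values, with $\A(x)\in G_{\rho(x)}$ for all $x$, then the homogenized tensor of $\A$ belongs to $G_{\langle\rho\rangle}$.
\end{theorem}

Any $A\in G_\theta$ lies between the harmonic and arithmetic means of the two phases. In particular,
\begin{equation}\label{eq:VR}
|A-A_1|\leq C\theta .
\end{equation}

\subsection{The Hashin--Shtrikman values}

Let $a=(\lambda_2+\mu_2)/(\lambda_2+2\mu_2)\in(0,1)$. For a fully symmetric fourth-order tensor $T$, we define $\gamma(T)\in\tM$ by
$$
\gamma(T)\tau=\frac1{\mu_2}\Big(\frac{M\tau+\tau M}{2}-a\,T\tau\Big),\qquad\mbox{where }M=T\,\Id .
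$$
For a unit vector $n$, we set $\Gamma(n)=\gamma(n^{\otimes4})$, so that
$$
\tau\cdot\Gamma(n)\tau=\frac1{\mu_2}\big(|\tau n|^2-a\,(n\cdot\tau n)^2\big).
$$
The Fourier multiplier $\Gamma$ with symbol $\Gamma(\omega)$ for $k\neq0$, and $0$ for $k=0$, is the Green operator of $A_2$: for $p\in L^2(\T^d,\cS)$, the field $\Gamma p$ is the strain of a periodic displacement, and $\dv(A_2\Gamma p-p)=0$. Since $A_2^{1/2}\Gamma A_2^{1/2}$ is an orthogonal projection, we have
\begin{equation}\label{eq:proj}
0\leq\Gamma\leq A_2^{-1}.
\end{equation}
A direct computation gives, again with $M=T\,\Id$,
\begin{equation}\label{eq:traces}
\gamma(T)\,\Id=\gamma_0\,M,\qquad \sum_{i=1}^m\tau_i\cdot\gamma(T)\tau_i=\gamma_1\Tr M,
\end{equation}
where
$$
\gamma_0=\frac{1-a}{\mu_2},\qquad\gamma_1=\frac{(d-1)(d+2-2a)}{2d\mu_2}.
$$
The Hashin--Shtrikman values $\kappa_+(\theta)$ and $\mu_+(\theta)$ are defined by
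\begin{equation}\label{eq:HS}
\frac{1-\theta}{\kappa_2-\kappa_+(\theta)}=\frac1{\kappa_2-\kappa_1}-\frac{\gamma_0\theta}{d},
\qquad
\frac{1-\theta}{\mu_2-\mu_+(\theta)}=\frac1{\mu_2-\mu_1}-\frac{2\gamma_1\theta}{m}.
\end{equation}
It is known~\cite{HS,Hill} that $\kappa_+(\theta)$ is the largest value of $\kappa$ among the isotropic tensors of $G_\theta$.

\section{Composites with maximal bulk modulus}\label{sec:main}

\subsection{Presentation of the main results}

Our first result concerns the quantity
$$
\mu_{\min}(\theta)=\min\big\{\mu,\quad(\theta,\kappa_+(\theta),\mu)\in G^{\rm iso}\big\}.
$$

\begin{theorem}\label{th:iso}
Let $d\geq2$. Under Assumption~\ref{ass}, there exist $\theta_0,c,C>0$ such that
$$
\forall\theta\in(0,\theta_0],\qquad c\,\theta^2\log\frac1\theta\leq\mu_+(\theta)-\mu_{\min}(\theta)\leq C\,\theta^2\log\frac1\theta .
$$
\end{theorem}

When $d\geq3$, the same logarithm can be found at any fixed volume fraction, among anisotropic tensors. This leads to our second result.

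\begin{theorem}\label{th:main}
Under Assumption~\ref{ass}, the following sets are not semialgebraic, nor subanalytic:
\begin{itemize}
\item[(i)] the set $G^{\rm iso}$, for any $d\geq2$;
\item[(ii)] the set $G_\theta$, for any $d\geq3$ and any $\theta\in(0,1)$.
\end{itemize}
\end{theorem}

The condition $\mu_1\neq\mu_2$ is necessary, since $G_\theta$ is otherwise a single point~\cite{Hill}. We do not treat the case $\kappa_1=\kappa_2$, and we do not know whether (ii) holds for $d=2$. Both proofs are postponed until Section~\ref{sec:proofs}.

\medskip

It is convenient to change variables. If $\theta<1$ and $A_2-A$ is invertible, we set
$$
H(\theta,A)=D^{-1}-(1-\theta)(A_2-A)^{-1}\in\tM
$$
and, with $H=H(\theta,A)$,
$$
g_\kappa(\theta,A)=\Id\cdot H\,\Id-\gamma_0\theta,\qquad g_\mu(\theta,A)=\sum_{i=1}^m\tau_i\cdot H\tau_i-\gamma_1\theta .
$$
For an isotropic tensor $A=A^{\kappa,\mu}$, we infer from~\eqref{eq:HS} that
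\begin{equation}\label{eq:giso}
g_\kappa=\frac{d(1-\theta)(\kappa_+-\kappa)}{(\kappa_2-\kappa_+)(\kappa_2-\kappa)},\qquad
g_\mu=\frac{m(1-\theta)(\mu_+-\mu)}{2(\mu_2-\mu_+)(\mu_2-\mu)} .
\end{equation}
The upper bound of Theorem~\ref{th:iso} is a special case of the following inequality, which assumes neither isotropy nor optimality.

\begin{proposition}\label{prop:bound}
For any $\theta\in(0,1/2]$ and $A\in G_\theta$, we have $g_\kappa(\theta,A)\geq0$ and
$$
-C\,g_\kappa(\theta,A)\leq g_\mu(\theta,A)\leq C\,\theta^2\log\frac1\theta+C_\theta\,g_\kappa(\theta,A)^{1/(2d+2)} .
$$
\end{proposition}

\subsection{A mixing formula}

The next lemma is the Hashin--Shtrikman principle with its remainder kept. We define $c_0>0$ as the minimum of $\frac1{2(\mu_2-\mu_1)}-\frac1{2\mu_2}$ and of
$$
\frac1{\kappa_2-\kappa_1}-\frac1{\kappa_2}\quad\mbox{if $\kappa_1<\kappa_2$},\qquad\qquad\frac1{\kappa_1-\kappa_2}\quad\mbox{if $\kappa_1>\kappa_2$}.
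$$
For a weight $\chi\geq0$, we write $(\xi,\eta)_\chi=\langle\chi\,\xi\cdot\eta\rangle$ and denote by $\|\cdot\|_\chi$ the associated norm.

\begin{lemma}\label{lem:mix}
Let $\rho:\T^d\to[0,1]$ with $\theta=\langle\rho\rangle<1$, and let $\chi=1-\rho$. Let $\bH:\T^d\to\tM$ with $|\bH|\leq c_0/2$. Assume that $\A=A_2-\chi\,(D^{-1}-\bH)^{-1}$ is uniformly elliptic, and let $A^\star$ be its homogenized tensor. Set
$$
F=\bH-\gamma(T[\rho]),\qquad\overline F=\frac{\langle\chi F\rangle}{1-\theta},\qquad f_\tau=(F-\overline F)\tau\quad\mbox{for $\tau\in\cS$}.
$$
Then $A_2-A^\star$ is invertible and
\begin{equation}\label{eq:mix}
H(\theta,A^\star)=\overline F+\frac{R}{1-\theta},
\end{equation}
where $R\in\tM$ satisfies, for all $\tau,\tau'\in\cS$,
\begin{equation}\label{eq:R}
|\tau'\cdot R\tau|\leq C\,\|f_\tau\|_\chi\,\|f_{\tau'}\|_\chi,\qquad
\tau\cdot R\tau\geq c\,\|f_\tau\|_\chi^2-C\,\|\Tr f_\tau\|_\chi^2 .
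\end{equation}
Moreover,
\begin{equation}\label{eq:gaps}
\begin{aligned}
(1-\theta)\,g_\kappa(\theta,A^\star)&=\langle\chi\,g_\kappa(\rho,\A)\rangle+\Id\cdot R\,\Id,\\
(1-\theta)\,g_\mu(\theta,A^\star)&=\langle\chi\,g_\mu(\rho,\A)\rangle+\textstyle\sum_i\tau_i\cdot R\tau_i,
\end{aligned}
\end{equation}
where the integrands are set to zero on $\{\chi=0\}$.
\end{lemma}

\begin{proof}
On the Hilbert space $X=L^2(\chi\,dx,\cS)$, consider the bounded self-adjoint operator
$$
Q\xi=(D^{-1}-\bH)\xi-\Gamma(\chi\xi).
$$
By~\eqref{eq:proj}, we have $0\leq(\xi,\Gamma(\chi\xi))_\chi\leq(\xi,A_2^{-1}\xi)_\chi$. Let $J$ be the identity if $\kappa_1<\kappa_2$, and the reflection $J\xi=\xi-\frac2d(\Tr\xi)\Id$ otherwise. In the first case, $Q\geq c_0/2$. In the second case, the quadratic form of $Q$ is at least $c_0/2$ on unit trace-free fields, and at most $-c_0/2$ on unit fields proportional to $\Id$. In both cases,
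\begin{equation}\label{eq:coer}
(J\xi,Q\xi)_\chi\geq\frac{c_0}2\,\|\xi\|_\chi^2 .
\end{equation}
The subspace $X_0=\{\xi\in X,\ \langle\chi\xi\rangle=0\}$ is stable under $J$. The compression $Q_0$ of $Q$ to $X_0$ is therefore invertible, with $\|Q_0^{-1}\|\leq2/c_0$. We define $R$ by
$$
\tau'\cdot R\tau=(f_{\tau'},Q_0^{-1}f_\tau)_\chi .
$$
The first bound in~\eqref{eq:R} is clear. With $\eta=Q_0^{-1}f_\tau$, we have
$$
\tau\cdot R\tau=(J\eta,Q\eta)_\chi+(f_\tau-Jf_\tau,\eta)_\chi ,
$$
and the second bound follows from~\eqref{eq:coer}, Young's inequality and $\|f_\tau\|_\chi\leq C\|\eta\|_\chi$.

For a constant $\tau$, we have $\Gamma(\chi\tau)=-\gamma(T[\rho])\tau$, and thus $Q\tau=(D^{-1}-\overline F)\tau-f_\tau$. Let $\xi=\tau+Q_0^{-1}f_\tau$. Then $Q\xi$ is orthogonal to $X_0$, so it is a constant $\sigma$. The strain field $\epsilon=\sigma+\Gamma(\chi\xi)$ equals $(D^{-1}-\bH)\xi$ where $\chi>0$. Hence $\A\epsilon=A_2\epsilon-\chi\xi$ everywhere, and this field is divergence-free. Taking its mean, we obtain $(A_2-A^\star)\sigma=(1-\theta)\tau$. Since $\tau$ is arbitrary, $A_2-A^\star$ is invertible. In addition,
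$$
(1-\theta)\,\tau'\cdot\sigma=(Q\tau',\xi)_\chi=(1-\theta)\,\tau'\cdot(D^{-1}-\overline F)\tau-\tau'\cdot R\tau ,
$$
which is~\eqref{eq:mix}. Finally, $\bH=H(\rho,\A)$ where $\chi>0$, and $\Tr(T[\rho]\,\Id)=\rho-\theta$. We thus deduce~\eqref{eq:gaps} from~\eqref{eq:mix} and~\eqref{eq:traces}.
\end{proof}

A mixture of the pure phases corresponds to $\rho\in\{0,1\}$ and $\bH=0$. In that case,~\eqref{eq:mix} gives $|H(\theta,A^\star)|\leq C_\theta$. The map $H(\theta,\cdot)$ is therefore well defined and continuous on $G_\theta$ for any $\theta<1$.

In view of~\eqref{eq:VR}, we can fix $\theta_1\in(0,1/2]$ such that $|H(\theta,A)|\leq c_0/2$ whenever $\theta\leq\theta_1$ and $A\in G_\theta$. Lemma~\ref{lem:mix} then also applies to any periodic mixture of finitely many such composites and of the pure phase $A_2$.

\subsection{Mixtures of the pure phases}

We now attach a Hessian field to each microstructure. The last estimate below, which is only used for Theorem~\ref{th:main}(ii), involves the quantity
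$$
g_\perp(\theta,A)=\sigma^d\cdot H(\theta,A)\,(\sigma^d-\Id).
$$

\begin{lemma}\label{lem:pure}
Let $\rho:\T^d\to\{0,1\}$ with $\theta=\langle\rho\rangle<1$, let $\chi=1-\rho$, and let $A^\star$ be the homogenized tensor of $\chi A_1+\rho A_2$. Set
$$
\overline T=\frac1{1-\theta}\sum_{k\neq0}|\widehat\rho(k)|^2\,\omega^{\otimes4},\qquad M=\big(\overline T+T[\rho]\big)\Id .
$$
Then $M$ is a Hessian field with mean $\overline M\geq0$, and $\Tr M=\rho$, $\|M\|_2\leq2$, $\|M\|_4\leq C$. With $H$, $g_\kappa$, $g_\mu$ and $g_\perp$ evaluated at $(\theta,A^\star)$, and for any constant fourth-order tensor $T_0$, we have
\begin{align}
c\,\|M\|_\chi^2&\leq(1-\theta)\,g_\kappa,\label{eq:p1}\\
-C\,\|M\|_\chi^2\leq(1-\theta)\,g_\mu&\leq C\,\|T[\rho]-T_0\|_\chi^2,\label{eq:p2}\\
(1-\theta)\,|H\,\Id-\gamma_0\overline M|&\leq C\,\|M\|_\chi,\label{eq:p3}\\
\frac a{\mu_2}\sum_{k\neq0}|\widehat\rho(k)|^2\,\omega_d^2\,(1-\omega_d^2)&\leq(1-\theta)\,g_\perp+C\,\|M\|_\chi .\label{eq:p4}
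\end{align}
\end{lemma}

\begin{proof}
We have $\widehat M(k)=\widehat\rho(k)\,\omega\otimes\omega$ for $k\neq0$, and $\sum_{k\neq0}|\widehat\rho(k)|^2=\theta(1-\theta)$. Together with Lemma~\ref{lem:harm}, this gives the properties of $M$.

By Parseval's identity, $\langle\chi\,T[\rho]\rangle=-(1-\theta)\overline T$. In Lemma~\ref{lem:mix}, we thus have $\overline F=\gamma(\overline T)$ and $f_\tau=-\gamma(\overline T+T[\rho])\tau$. Since the weighted mean is the best constant approximation in the norm $\|\cdot\|_\chi$, we get $\|f_\tau\|_\chi\leq C|\tau|\,\|T[\rho]-T_0\|_\chi$, and in particular $\|f_\tau\|_\chi\leq C|\tau|$. By~\eqref{eq:traces},
$$
f_{\Id}=-\gamma_0M,\qquad\Tr f_\tau=-\gamma_0\,M\cdot\tau ,
$$
and $f_{\Id}$ is trace-free where $\chi=1$. The bounds~\eqref{eq:p1}--\eqref{eq:p3} now follow from~\eqref{eq:mix}--\eqref{eq:gaps}. For~\eqref{eq:p4}, we use that
\begin{equation}\label{eq:perp}
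\sigma^d\cdot\Gamma(\omega)(\sigma^d-\Id)=\frac a{\mu_2}\,\omega_d^2\,(1-\omega_d^2),
\end{equation}
and that $\sigma^d\cdot R(\sigma^d-\Id)\geq-C\|M\|_\chi$ by~\eqref{eq:R}.
\end{proof}

\section{Two inequalities for Hessian fields}\label{sec:hess}

In view of Lemma~\ref{lem:pure}, we have to show that $T[\rho]$ is small in the first phase when $M$ nearly vanishes there. We first prove that $M$ is then close to the compact convex set
$$
K=\{N\in\cS,\quad N\geq0,\quad\Tr N\leq1\}.
$$
We next prove that, for such a field, $T[\rho]$ is close to $M\otimes M/\Tr M$.

\subsection{An integrated maximum principle}

\begin{lemma}\label{lem:max}
Let $M=\overline M+\nabla^2\phi$ be a Hessian field such that $\overline M\geq0$ and $\chi=1-\Tr M\geq0$. For any unit vector $n$, the positive part of $P=-n\cdot Mn$ satisfies
\begin{equation}\label{eq:max}
\langle P_+^2\rangle\leq\langle\chi P_+\rangle .
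\end{equation}
\end{lemma}

\begin{proof}
After convolution with a Fej\'er kernel, we may assume that $\phi$ is a trigonometric polynomial. We let it evolve by the heat equation in the single direction $n$, namely $\partial_t\phi=\partial_n^2\phi$. This flow averages translations, so it preserves the inequality $\chi\geq0$. Set $Y=\chi-P$ and $\Delta_\perp=\Delta-\partial_n^2$. Up to additive constants, $P=-\partial_n^2\phi$ and $Y=-\Delta_\perp\phi$. Hence
\begin{equation}\label{eq:compat}
\partial_n^2Y=\Delta_\perp P .
\end{equation}
Let $b$ and $h$ be smooth functions vanishing on $(-\infty,0]$, where $b''\geq0$ is supported in $[0,\eps]$ and has integral one, and $h''(p)=p\,b''(p)$. An integration by parts gives
$$
\frac d{dt}\big\langle b(P)Y+h(P)\big\rangle=-\big\langle b''(P)\,\chi\,|\partial_nP|^2\big\rangle-2\big\langle\partial_n(b(P))\,\partial_nY\big\rangle .
$$
The first term is nonpositive. So is the second, because~\eqref{eq:compat} yields
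$$
\big\langle\partial_n(b(P))\,\partial_nY\big\rangle=-\big\langle b(P)\,\Delta_\perp P\big\rangle=\big\langle b'(P)\,|\nabla_\perp P|^2\big\rangle\geq0 .
$$
All nonconstant Fourier modes of $P$ satisfy $k\cdot n\neq0$. As $t\to\infty$, the function $P$ thus converges uniformly to $-n\cdot\overline Mn\leq0$, while $Y$ remains bounded. The nonincreasing quantity $\langle b(P)Y+h(P)\rangle$ therefore tends to $0$, and it is nonnegative at $t=0$. When $\eps\to0$, we have $b(p)\to p_+$ and $h(p)\to0$ locally uniformly. We obtain $\langle P_+(\chi-P)\rangle\geq0$, which is~\eqref{eq:max}.
\end{proof}

\begin{lemma}\label{lem:dist}
The field $M$ of Lemma~\ref{lem:pure} satisfies $\|\dist(M,K)\|_2\leq C\,\|M\|_\chi^{1/(d+1)}$.
\end{lemma}

\begin{proof}
Let $\nu(x)\geq0$ be the negative part of the smallest eigenvalue of $M(x)$. Since $\Tr M\leq1$, the matrix $(M+\nu\,\Id)/(1+d\nu)$ belongs to $K$, and thus $\dist(M,K)\leq C\nu$. For $\eta\in(0,1]$, let $(n_j)$ be an $\eta$-net of the unit sphere with at most $C\eta^{1-d}$ points. Then
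$$
\nu\leq\max_j\,(-n_j\cdot Mn_j)_++2\eta\,|M| .
$$
Lemma~\ref{lem:max} gives $\langle\nu^2\rangle\leq C\eta^{1-d}\|M\|_\chi+C\eta^2$. We conclude by optimizing in $\eta$, recalling that $\|M\|_\chi\leq2$.
\end{proof}

\subsection{A logarithmic estimate}

We start with an identity for the heat flow of a Hessian field.

\begin{lemma}\label{lem:entropy}
Let $W(t,\cdot)$ be smooth Hessian fields such that $\partial_tW=\Delta W$. Set
$$
r=\Tr W,\qquad q=r^2-|W|^2,\qquad Z=W/r .
$$
Wherever $r>0$, we have
\begin{equation}\label{eq:entropy}
\partial_t(q\log r)=\dv\mathcal J-r^2\,|\nabla Z|^2-2\,\nabla r\cdot(\Id-Z)\nabla r,
\end{equation}
where $\mathcal J=(2\log r+1)(r\,\Id-W)\nabla r+\frac qr\nabla r-\frac12\nabla q$.
\end{lemma}

\begin{proof}
Since $W$ is a Hessian field, we have $\Delta W=\nabla^2r$ and $\dv(r\,\Id-W)=0$. Hence
$$
\partial_tq=2\,(r\,\Id-W)\cdot\nabla^2r=2\dv\big((r\,\Id-W)\nabla r\big),
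$$
and consequently
$$
\partial_t(q\log r)=\dv\Big(2\log r\,(r\,\Id-W)\nabla r+\frac qr\nabla r\Big)-2\,\nabla r\cdot(\Id-Z)\nabla r-\nabla\Big(\frac qr\Big)\cdot\nabla r .
$$
Expanding the gradients of $W=rZ$ and of $q/r=r-r|Z|^2$, we also find
$$
r^2|\nabla Z|^2-\nabla\Big(\frac qr\Big)\cdot\nabla r=|\nabla W|^2-|\nabla r|^2=\frac12(\partial_t-\Delta)q=\dv\Big((r\,\Id-W)\nabla r-\frac12\nabla q\Big).
$$
These two relations give~\eqref{eq:entropy}.
\end{proof}

If $W$ is positive definite, then $0\leq Z\leq\Id$, and both terms following the divergence in~\eqref{eq:entropy} are nonpositive. This is the source of the next estimate.

\begin{proposition}\label{prop:log}
Let $s\in(0,1/2]$, and let $M\in L^4(\T^d,\cS)$ be a Hessian field with $\overline M\geq0$ and $\Tr\overline M\leq s$. For any measurable $\chi:\T^d\to[0,1]$, we have
$$
\|T[\Tr M]\|_\chi^2\leq C\,s^2\log\frac1s+C\,\|M\|_\chi^2+C_s\,\cE,\qquad\mbox{where }\cE=\|\dist(M,K)\|_2\,\big(1+\|M\|_4^2\big).
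$$
\end{proposition}

\begin{proof}
We set $W_t=e^{t\Delta}M+s\,\Id$ and $T_t=e^{t\Delta}T[\Tr M]$, and we use the notation $r$, $q$, $Z$ of Lemma~\ref{lem:entropy}. The proof proceeds in four steps.

\medskip\noindent{\bf Step 1: the exceptional set.}
For $\delta>0$, let $U_\delta=\{W\in\cS,\ \dist(W-s\,\Id,K)<\delta\}$. On $U_{s/2}$, we have $W\geq\frac s2\Id$, and therefore
\begin{equation}\label{eq:U}
s\leq r\leq C,\qquad0\leq Z\leq\Id,\qquad|Z|\leq1,\qquad q\geq0 .
\end{equation}
Let $\zeta\in C_0^\infty(U_{s/2})$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ on $U_{s/3}$. Define
$$
E=\Big\{x\in\T^d,\quad\sup_{t>0}\big(e^{t\Delta}\dist(M,K)\big)(x)>s/4\Big\}.
$$
The distance to $K$ is convex. For almost every $x\notin E$, we thus have $W_t(x)\in U_{s/3}$ for all $t\geq0$. By Lemma~\ref{lem:harm}, $|E|^{1/2}\leq C_s\|\dist(M,K)\|_2$. The Cauchy--Schwarz inequality and the square function estimate of the same lemma then give
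\begin{equation}\label{eq:bad}
\int_E|W_0|^2+\int_E\int_0^\infty|\nabla W_t|^2\,dt\leq C_s\,\cE .
\end{equation}

\medskip\noindent{\bf Step 2: entropy dissipation.}
Let $\Phi(W)=\zeta(W)\,q\log r$, which is smooth and compactly supported in $\cS$. We have
$$
\partial_t\Phi(W_t)=\zeta\,\partial_t(q\log r)+q\log r\ \zeta'(W_t)\cdot\Delta W_t .
$$
We insert~\eqref{eq:entropy}, integrate over $\T^d$, and integrate by parts the terms containing $\dv\mathcal J$ and $\Delta W_t$. The resulting integrands contain a derivative of $\zeta$. They thus vanish outside $E$, and they are bounded by $C_s|\nabla W_t|^2$. Using~\eqref{eq:U} and~\eqref{eq:bad}, we obtain
$$
\cD:=\int_0^\infty\!\!\int_{\T^d\setminus E}r^2\,|\nabla Z|^2\leq\langle\Phi(W_0)\rangle-\Phi(\overline W)+C_s\,\cE,\qquad\mbox{where }\overline W=\overline M+s\,\Id .
$$
Since $ds\leq\Tr\overline W\leq(d+1)s$, we have $-\Phi(\overline W)\leq Cs^2\log(1/s)$. By~\eqref{eq:U}, we have $\Phi\leq C\zeta q$. Parseval's identity gives $\langle q(W_0)\rangle=q(\overline W)\leq Cs^2$, because the Fourier coefficients of $W_0$ and of its trace have the same norm for $k\neq0$. With~\eqref{eq:bad}, we deduce that $\langle\Phi(W_0)\rangle\leq Cs^2+C_s\cE$. Hence
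\begin{equation}\label{eq:D}
\cD\leq C\,s^2\log\frac1s+C_s\,\cE .
\end{equation}

\medskip\noindent{\bf Step 3: comparison of $T_t$ with a local quantity.}
Let $S(W)=\zeta(W)\,W\otimes W/r$ and $S_t=S(W_t)$. We define $(\curl S_t)_{pijkl}=\partial_p(S_t)_{ijkl}-\partial_i(S_t)_{pjkl}$. On the open set where $W_t\in U_{s/3}$, we have $S_t=W_t\otimes Z$. Since $W_t$ is a Hessian field, it follows that, on this set,
$$
(\curl S_t)_{pijkl}=(W_t)_{ij}\,\partial_pZ_{kl}-(W_t)_{pj}\,\partial_iZ_{kl},\qquad\Id\cdot S_t\,\Id=r .
$$
Therefore,
\begin{equation}\label{eq:curl}
\int_0^\infty\Big(\|\curl S_t\|_2^2+\|\nabla(\Id\cdot S_t\,\Id-r)\|_2^2\Big)\,dt\leq C\,\cD+C_s\,\cE .
\end{equation}
Fix a frequency $k\neq0$ and let $V=\widehat{S_t}(k)$. For $1\leq j\leq4$, let $\Pi_j$ be the orthogonal projection onto $\omega$ acting on the $j$-th index. These projections commute, and the symmetries of $W\otimes W$ imply that $|V-\Pi_jV|$ does not depend on $j$. Thus
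$$
|k|^2\,\big|V-(\omega^{\otimes4}\cdot V)\,\omega^{\otimes4}\big|^2\leq4\,|k|^2\,|V-\Pi_1V|^2\leq C\,\big|\widehat{\curl S_t}(k)\big|^2 .
$$
Contracting with $\Id\otimes\Id$ gives the same bound for $|k|^2\,|\Id\cdot V\Id-\omega^{\otimes4}\cdot V|^2$. Since $\widehat{T_t}(k)=\widehat r(k)\,\omega^{\otimes4}$, we infer from~\eqref{eq:curl} that
\begin{equation}\label{eq:TS}
\int_0^\infty\|\nabla(T_t-S_t)\|_2^2\,dt\leq C\,\cD+C_s\,\cE .
\end{equation}

\medskip\noindent{\bf Step 4: return to the initial time.}
Let $w_t=e^{t\Delta}S_0-S_t$. Then $w_0=0$ and
$$
(\partial_t-\Delta)w_t=\sum_{p=1}^dS''(W_t)\big[\partial_pW_t,\partial_pW_t\big].
$$
Outside $E$, the right-hand side equals $2r\sum_p\partial_pZ\otimes\partial_pZ$, whose norm is at most $2r|\nabla Z|^2$. On $E$, it is bounded by $C_s|\nabla W_t|^2$.

By~\eqref{eq:U}, we have $|S|\leq\zeta r\leq C$, so $w_t$ is bounded. We also have
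\begin{equation}\label{eq:S0}
|S_0|\leq(\Tr W_0)_+\leq\Tr W_0+C\dist(M,K).
\end{equation}
Applying $e^{t\Delta}$ to this inequality and using the definition of $E$, we see that $|w_t|\leq2r+Cs\leq Cr$ outside $E$. The energy estimate for the heat equation now yields
$$
\int_0^\infty\|\nabla w_t\|_2^2\,dt\leq\int_0^\infty\big\langle|w_t|\,|(\partial_t-\Delta)w_t|\big\rangle\,dt\leq C\,\cD+C_s\,\cE .
$$
Since $e^{t\Delta}(T_0-S_0)=(T_t-S_t)-w_t$, this bound and~\eqref{eq:TS} give
$$
\big\|T_0-S_0+\langle S_0\rangle\big\|_2^2=2\int_0^\infty\big\|\nabla e^{t\Delta}(T_0-S_0)\big\|_2^2\,dt\leq C\,\cD+C_s\,\cE .
$$
Finally, $|S_0|\leq C(|M|+s)$. Moreover,~\eqref{eq:S0} and the boundedness of $S_0$ imply that $|\langle S_0\rangle|^2\leq Cs^2+C\cE$. In view of~\eqref{eq:D}, this concludes the proof of Proposition~\ref{prop:log}.
\end{proof}

\section{Composites with a logarithmic loss of shear stiffness}\label{sec:constr}

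We first recover the lamination formula of~\cite{FM}. Let $A'\in G_{\theta'}$ with $\theta'\leq\theta_1$, and let $\theta\in[\theta',1)$. We layer $A'$ with $A_2$, orthogonally to $\be_i$, so as to reach the volume fraction $\theta$. Then $T[\rho]=(\rho-\theta)\be_i^{\otimes4}$, and the field $F$ of Lemma~\ref{lem:mix} is constant where $\chi>0$. We obtain a tensor $A\in G_\theta$ such that
\begin{equation}\label{eq:coat}
H(\theta,A)=H(\theta',A')+(\theta-\theta')\,\Gamma(\be_i).
\end{equation}
This operation changes neither $g_\kappa$ nor $g_\mu$. Starting from $A_1$ and iterating, we obtain, for any $\rho_1,\dots,\rho_d\geq0$ with sum $\rho\leq\theta_1$, a tensor $L(\rho_1,\dots,\rho_d)\in G_\rho$ for which
\begin{equation}\label{eq:L}
H=\sum_{i=1}^d\rho_i\,\Gamma(\be_i),\qquad g_\kappa=g_\mu=0 .
\end{equation}

\subsection{A recursive construction}

Let $s_0=\theta_1/(2d)$. For $0<s\leq2s_0$, let $\cK_s$ be the set of tensors $A\in G_{2s}$ such that
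$$
H(2s,A)\,\Id=\gamma_0\,s\,(\sigma^1+\sigma^2)\qquad\mbox{and, if $d\geq3$,}\qquad H(2s,A)\,\sigma^d=0 .
$$
This set is compact, is invariant under the rotations of the plane $(\be_1,\be_2)$, and contains $L(s,s,0,\dots,0)$. We may thus define
$$
\Lambda(s)=\max_{A\in\cK_s}\,(1-2s)\,g_\mu(2s,A)\geq0 .
$$

\begin{lemma}\label{lem:stair}
For any $s\in(0,s_0]$, we have $\Lambda(s)\geq c\,s^2\log(1/s)$.
\end{lemma}

\begin{proof}
Let $\Gamma_+=\Gamma(\be_1)+\Gamma(\be_2)$, and let $\Gamma_\times$ be its image under the rotation of angle $\pi/4$ in the plane $(\be_1,\be_2)$. Since $a\neq0$ and $\be_1^{\otimes4}+\be_2^{\otimes4}$ is not invariant under this rotation, we have $\Gamma_+\neq\Gamma_\times$. Let $A'\in\cK_{2s}$ be a maximizer for $\Lambda(2s)$, and let $H'=H(4s,A')$. By the triangle inequality, $H'$ is at distance at least $s|\Gamma_+-\Gamma_\times|$ from one of $2s\Gamma_+$ and $2s\Gamma_\times$. After rotating $A'$ if necessary, we may assume that
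\begin{equation}\label{eq:far}
|H'-2s\,\Gamma_+|\geq s\,|\Gamma_+-\Gamma_\times| .
\end{equation}
For $1\leq i\leq d$, define on $[0,1)^d$
\begin{equation}\label{eq:rhoi}
\rho_i(x)=2s\quad\mbox{if $x_i<1/2$},\qquad\rho_i(x)=0\quad\mbox{otherwise}.
\end{equation}
We place $A'$ in $\Omega=\{\rho_1=\rho_2=2s\}$ and $L(\rho_1,\rho_2,0,\dots,0)$ elsewhere. The local volume fraction is $\rho=\rho_1+\rho_2$, so the homogenized tensor $A^\star$ belongs to $G_{2s}$. Since $\rho_i$ only depends on $x_i$, we have
$$
\gamma(T[\rho])=(\rho_1-s)\,\Gamma(\be_1)+(\rho_2-s)\,\Gamma(\be_2),
$$
and therefore
$$
F=s\,\Gamma_++\mathbf 1_\Omega\,(H'-2s\,\Gamma_+).
$$
The tensor $H'-2s\Gamma_+$ vanishes on $\Id$, and also on $\sigma^d$ if $d\geq3$. For these loadings $f_\tau=0$, and Lemma~\ref{lem:mix} shows that $A^\star\in\cK_s$.

Being symmetric, the tensor $H'-2s\Gamma_+$ takes trace-free values, so $\Tr f_\tau=0$ for all $\tau$. Since $|\Omega|=1/4$ and $\chi\geq1/2$, we deduce from~\eqref{eq:R}, \eqref{eq:gaps} and~\eqref{eq:far} that
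$$
\Lambda(s)\geq(1-2s)\,g_\mu(2s,A^\star)\geq\frac14\,\Lambda(2s)+c\,|H'-2s\Gamma_+|^2\geq\frac14\,\Lambda(2s)+c\,s^2 .
$$
Thus $\Lambda(s)/s^2\geq\Lambda(2s)/(2s)^2+c$. This inequality can be applied $1+\lfloor\log_2(s_0/s)\rfloor$ times, which gives the result.
\end{proof}

\subsection{Case of isotropic composites}

\begin{lemma}\label{lem:isolow}
For any $\theta\in(0,\theta_1/4]$, there exists an isotropic tensor $A\in G_\theta$ such that $g_\kappa(\theta,A)=0$ and $g_\mu(\theta,A)\geq c\,\theta^2\log(1/\theta)$.
\end{lemma}

\begin{proof}
Let $s=\theta/d\leq s_0/2$, and let
$$
\cK=\big\{A\in G_\theta,\quad H(\theta,A)\,\Id=\gamma_0\,s\,\Id\big\}.
$$
This set is compact and invariant under orthogonal changes of frame, and $g_\kappa$ vanishes on it.

With $\rho_i$ given by~\eqref{eq:rhoi}, we place a maximizer for $\Lambda(2s)$ in the subcube where $\rho_1=\rho_2=2s$ and all other $\rho_i$ vanish. We place $L(\rho_1,\dots,\rho_d)$ elsewhere. The local volume fraction is $\sum_i\rho_i$, with mean $\theta$. As in the previous proof, we find that $F\,\Id=\gamma_0s\,\Id$ everywhere, so that $f_{\Id}=0$ and $\Tr f_\tau=0$ for all $\tau$. The homogenized tensor $A^\star$ thus belongs to $\cK$, and
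$$
(1-\theta)\,g_\mu(\theta,A^\star)\geq2^{-d}\Lambda(2s)\geq c\,\theta^2\log\frac1\theta .
$$
It remains to show that a maximizer $A$ of $g_\mu(\theta,\cdot)$ on $\cK$ is isotropic. If not, $A$ has an image $A'\neq A$ under some orthogonal change of frame. We layer $A$ and $A'$ in equal proportions. Then $\rho$ is constant, and $F=\bH$ is a nonconstant field such that $F\,\Id$ is constant. By Lemma~\ref{lem:mix}, the homogenized tensor belongs to $\cK$ and has a strictly larger value of $g_\mu$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proofs of Proposition~\ref{prop:bound} and Theorem~\ref{th:iso}}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
By continuity of $H(\theta,\cdot)$ on $G_\theta$, it suffices to consider a periodic mixture of the pure phases. Let $M$ be the field of Lemma~\ref{lem:pure}. The inequalities $g_\kappa\geq0$ and $g_\mu\geq-Cg_\kappa$ follow from~\eqref{eq:p1} and~\eqref{eq:p2}. We next use~\eqref{eq:p2} with $T_0=0$, Proposition~\ref{prop:log} with $s=\theta$, and Lemma~\ref{lem:dist}. This gives
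$$
g_\mu\leq C\,\theta^2\log\frac1\theta+C\,\|M\|_\chi^2+C_\theta\,\|M\|_\chi^{1/(d+1)} .
$$
We conclude using $\|M\|_\chi\leq2$ and~\eqref{eq:p1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iso}]
Let $A^{\kappa,\mu}\in G_\theta$ with $\theta$ small. By~\eqref{eq:giso} and~\eqref{eq:VR}, we have $g_\kappa=0$ if and only if $\kappa=\kappa_+(\theta)$, and $g_\mu$ equals $\mu_+(\theta)-\mu$ up to a factor lying in $[c,C]$. The upper bound thus follows from Proposition~\ref{prop:bound}, and the lower bound from Lemma~\ref{lem:isolow}.
\end{proof}

\subsection{Case of a fixed volume fraction}

We now assume that $d\geq3$ and fix $\theta\in(0,1)$. We impose algebraic conditions on the tensor which force most of the second phase to act as layers orthogonal to $\be_d$. What remains behaves like a dilute composite in dimension $d-1$. More precisely, for $s>0$, we set
\begin{equation}\label{eq:psi}
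\begin{aligned}
\mathcal F_s&=\Big\{A\in G_\theta,\quad H(\theta,A)\,\Id=\gamma_0\big(s\,\sigma^1+s\,\sigma^2+(\theta-2s)\,\sigma^d\big),\quad g_\perp(\theta,A)=0\Big\},\\
\psi(s)&=\max_{A\in\mathcal F_s}g_\mu(\theta,A).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:fixed}
For any $0<s\leq\min(s_0,\theta/2)$, the compact set $\mathcal F_s$ is not empty and
$$
c\,s^2\log\frac1s\leq\psi(s)\leq\frac{C}{1-\theta}\,s^2\log\frac1s .
$$
\end{proposition}

\begin{proof}
Let $A'\in\cK_s$ be a maximizer for $\Lambda(s)$, and apply~\eqref{eq:coat} with $i=d$. By~\eqref{eq:traces} and~\eqref{eq:perp}, the resulting tensor belongs to $\mathcal F_s$. It has the same value of $g_\mu$ as $A'$, so the lower bound follows from Lemma~\ref{lem:stair}.

We turn to the upper bound. Let $A\in\mathcal F_s$, and note that $g_\kappa(\theta,A)=0$. Consider a sequence of periodic mixtures of the pure phases, with volume fraction $\theta$, whose homogenized tensors converge to $A$. We use the notation of Lemma~\ref{lem:pure} and omit the index of the sequence. By~\eqref{eq:p1}, \eqref{eq:p4} and Lemma~\ref{lem:dist},
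\begin{equation}\label{eq:lim}
\|M\|_\chi\to0,\qquad\|\dist(M,K)\|_2\to0,\qquad\sum_{k\neq0}|\widehat\rho(k)|^2\,\omega_d^2\,(1-\omega_d^2)\to0 .
\end{equation}
By~\eqref{eq:p3}, we also have $\overline M\to s\sigma^1+s\sigma^2+(\theta-2s)\sigma^d$.

Let $M'=(M_{ij})_{1\leq i,j\leq d-1}$. For almost every $x_d$, the field $M'(\cdot,x_d)$ is a Hessian field on $\T^{d-1}$. Its mean is the corresponding block of $\overline M$, which is nonnegative and eventually has trace at most $3s\leq1/2$. The distance from $M'$ to the $(d-1)$-dimensional version of $K$ is at most $\dist(M,K)$. Let $T'$ be the field obtained by computing $T[\Tr M']$ on each slice. We apply Proposition~\ref{prop:log} on each slice, with $3s$ in place of $s$, and integrate in $x_d$. The Cauchy--Schwarz inequality gives
$$
\|T'\|_\chi^2\leq C\,s^2\log\frac1s+C\,\|M\|_\chi^2+C_s\,\|\dist(M,K)\|_2\,\big(1+\|M\|_4^2\big),
$$
and hence, by~\eqref{eq:lim},
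\begin{equation}\label{eq:slice}
\limsup\,\|T'\|_\chi^2\leq C\,s^2\log\frac1s .
\end{equation}

We now compare $T'$ with $T[\rho]$. Write $\omega=\omega'+\omega_d\be_d$. The Fourier coefficients of $T'$ are $\widehat\rho(k)\,|\omega'|^{-2}(\omega')^{\otimes4}$, with the value $0$ if $\omega'=0$. Those of $M_{dd}-\overline M_{dd}$ are $\widehat\rho(k)\,\omega_d^2$. Expanding $\omega^{\otimes4}$ and using $|\omega'|^2+\omega_d^2=1$, we get
$$
\Big|\omega^{\otimes4}-|\omega'|^{-2}(\omega')^{\otimes4}-\omega_d^2\,\be_d^{\otimes4}\Big|^2\leq C\,\omega_d^2\,(1-\omega_d^2).
$$
In view of~\eqref{eq:lim}, this implies that
$$
\big\|T[\rho]+\overline M_{dd}\,\be_d^{\otimes4}-T'-M_{dd}\,\be_d^{\otimes4}\big\|_2\to0,\qquad\|M_{dd}\|_\chi\to0 .
$$
We apply~\eqref{eq:p2} with $T_0=-\overline M_{dd}\,\be_d^{\otimes4}$ and pass to the limit using~\eqref{eq:slice}. We obtain $(1-\theta)\,g_\mu(\theta,A)\leq Cs^2\log(1/s)$, as claimed.
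\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Assume that $G^{\rm iso}$ is semialgebraic. The functions $\kappa_+$ and $\mu_+$ are rational. By Lemma~\ref{lem:sa}, the function $\mu_+-\mu_{\min}$ is then semialgebraic, and it is equivalent to $\alpha\,\theta^p$ as $\theta\to0$, for some $\alpha>0$ and some rational $p$. The lower bound of Theorem~\ref{th:iso} imposes $p<2$, whereas the upper bound imposes $p\geq2$. This is a contradiction.

Assume next that $d\geq3$ and that $G_\theta$ is semialgebraic for some $\theta\in(0,1)$. Since $H(\theta,\cdot)$ is a rational map, the function $\psi$ defined by~\eqref{eq:psi} is semialgebraic. This contradicts Proposition~\ref{prop:fixed} in the same way.

Both sets are bounded. If one of them were subanalytic, it would be globally subanalytic, and the same argument would apply. \qed

\medskip

The proof also shows how far algebraic methods must remain from the truth. At maximal bulk modulus and for small $\theta$, any semialgebraic set containing $G^{\rm iso}$ allows values of $\mu_+-\mu$ at least as large as $\theta^p$, for some $p<2$. Any semialgebraic subset of $G^{\rm iso}$ only reaches values which are $O(\theta^2)$. A description of the G-closure involving transcendental functions is not excluded.

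\appendix

\section{Auxiliary results}\label{sec:app}

The first lemma gathers the periodic versions of the Calder\'on--Zygmund inequality, of the maximal inequality and of the Littlewood--Paley inequality.

\begin{lemma}[See~\cite{Stein1,Stein2}]\label{lem:harm}
There exists a constant $C$, depending only on $d$, such that, for functions on $\T^d$,
$$
\|\nabla^2\phi\|_4\leq C\,\|\Delta\phi\|_4,\qquad
\Big\|\sup_{t>0}|e^{t\Delta}f|\Big\|_2\leq C\,\|f\|_2,\qquad
\Big\|\Big(\int_0^\infty|\nabla e^{t\Delta}f|^2\,dt\Big)^{1/2}\Big\|_4\leq C\,\|f\|_4 .
$$
\end{lemma}

In the second lemma, a function is called semialgebraic when its graph is.

\begin{lemma}[See~\cite{BCR,vdDM}]\label{lem:sa}
Any set defined from semialgebraic sets by finitely many Boolean operations and quantifiers over real variables is semialgebraic. If $\psi:(0,\eps)\to(0,\infty)$ is semialgebraic, there exist $\alpha>0$ and a rational number $p$ such that $\psi(s)/s^p\to\alpha$ as $s\to0$. Both statements also hold for the class of globally subanalytic sets, which contains the semialgebraic sets and the bounded subanalytic sets.
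\end{lemma}

\end{document}
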